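\documentclass[twoside,11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem*{main}{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{qu}[equation]{Question}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\gm}{\mathbb{G}_m}
\newcommand{\mg}[1]{{#1}^{\times}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lla}{\la\!\la}
\newcommand{\rra}{\ra\!\ra}
\newcommand{\D}{\mathsf{D}}
\newcommand{\vf}{\varphi}
\newcommand{\dyn}[1]{\mathrm{#1}}
\newcommand{\diag}{\mathsf{diag}}
\newcommand{\Res}{\mathsf{R}_{\cc/\rr}}
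\newcommand{\SL}{\mathbf{SL}}
\newcommand{\SU}{\mathbf{SU}}
\newcommand{\SO}{\mathbf{SO}}
\newcommand{\Sp}{\mathbf{Sp}}
\newcommand{\Spin}{\mathbf{Spin}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Real linear algebraic groups and stable rationality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every connected linear algebraic group over the field of real numbers is stably rational, and in particular $R$-trivial.
The main new cases are the compact groups of types $\dyn{E}_6$, $\dyn{E}_7$ and $\dyn{E}_8$.

\medskip\noindent
{\sc Classification (MSC 2020):} 11E39, 11E81, 14E08, 20G20, 20G41
\end{abstract}

\maketitle

\section{Introduction}

A connected linear algebraic group need not be a rational variety, even if it is simply connected or adjoint; see \cite[\S 7.2]{PR94} and \cite{Mer96}.
Over the field $\rr$ no such example has been found, and the question whether one exists goes back to Platonov's work on spinor groups \cite{Pla79}.

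A variety $X$ is \emph{stably rational} if $X\times\mathbb{A}^m$ is rational for some $m$.
A stably rational group $H$ is \emph{$R$-trivial}, which means that $H(F)/R=\{1\}$ for every extension $F$ of the ground field \cite[Prop.~1]{Mer96}.
For a real group this concerns all fields containing $\rr$, and not only the Lie group $H(\rr)$.

The Bruhat decomposition reduces the problem to groups with compact derived group.
Platonov treated the spinor groups, and the work of Chernousov gives stable rationality for semisimple real groups without compact factors of type $\dyn{E}_6$, $\dyn{E}_7$ or $\dyn{E}_8$; see \cite{Che83}, \cite{CP98} and \cite{Tha99}.
To our knowledge these three types have remained open, even for $R$-triviality.
More recent positive results in type $\dyn{E}$, such as \cite{PTW12}, \cite{ACP21} and \cite{Ces26}, assume that the group is isotropic.
We remove the restriction.

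\begin{main}[Theorem~\ref{T:main}]
Every connected linear algebraic group over $\rr$ is stably rational.
\end{main}

Our argument has a parallel in work of Archita and Becher \cite{AB26}.
They control the multipliers of a totally decomposable involution by an auxiliary Pfister form, using Jacobson's Theorem and the Subform Theorem, and they produce these multipliers from values of binary subforms.
We use similar tools for exceptional groups.

Let $G$ be compact and simply connected of rank $r$.
A $G$-torsor induced from a maximal torus is described by $r$ structure constants, and the total space of the family of these torsors is stably rational.
Hence $G$ is stably rational if the constants that give the trivial torsor can be suitably parametrized.
In type $\dyn{E}_r$ we place the constants on the diagonal of a $9$-dimensional hermitian form.
For the trivial torsor, this form is a neighbor, of a special shape, of the Pfister form $16\times\la 1\ra$.
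The reason is that each root acts on it by a multiplier of an auxiliary Pfister form (Lemma~\ref{L:multiplier}).

Several other ingredients are borrowed.
Structure constants for groups split by a quadratic extension were introduced by Weisfeiler \cite{Wei71} and developed by Chernousov; see \cite{Che10}.
Comparing a torsor with a family of quadrics, as in Proposition~\ref{P:criterion}, is the method used for classical groups in \cite{Mer96}.
Lemma~\ref{L:slots} is a variant of the chain equivalence of Elman and Lam \cite{EL72}.
The relevance of the quadratic form $32\times\la1\ra$ for compact $\dyn{E}_8$ is known from Semenov's degree $5$ invariant \cite{Sem16}, \cite{GS10}, which we do not use.

Our argument adds variables, and we do not prove that the groups are rational.
That remains open; see Question~\ref{Q:rational}.

\section{Hermitian Pfister forms}

Our references for quadratic and hermitian forms are \cite{Lam05} and \cite{Scha85}.
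By a \emph{real field} we mean a formally real field containing $\rr$, and $F$ denotes such a field unless otherwise stated.
Varieties are geometrically irreducible.
The function field of an $F$-variety with a smooth $F$-point is again real.
We often use that a smooth affine quadric of positive dimension with a rational point is rational.

A \emph{form} is a nondegenerate hermitian form for the extension $F(i)/F$.
We write $h(v)$ for $h(v,v)$ and $\D(h)$ for the set of nonzero values of $h$.
Thus $\D\la1\ra$ is the group of norms from $F(i)$, and determinants are taken in $\mg{F}/\D\la1\ra$.
Witt cancellation holds for these forms.
A form is \emph{positive} if it has a diagonalization whose entries are sums of squares; it is then anisotropic.
With a sign convention suited to positive forms, we set
\[\lla a_1,\dots,a_n\rra=\la 1,a_1\ra\otimes\dots\otimes\la 1,a_n\ra\]
and call this an \emph{$n$-fold Pfister form}.
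A $4$-dimensional form of determinant $1$ is a scalar multiple of a $2$-fold Pfister form.

By Jacobson's Theorem \cite[Chap.~10, Theorem 1.1]{Scha85}, a form $h$ is determined up to isometry by the quadratic form $q_h:v\mapsto h(v)$ over $F$.
If $\rho$ is a Pfister form, then so is $q_\rho$.
Therefore $\D(\rho)$ is a group, and it consists of the $x\in\mg{F}$ with $x\rho\simeq\rho$ \cite[Chap.~X, Theorem 1.8]{Lam05}.

\begin{prop}\label{P:subform}
Let $\rho$ and $\pi$ be positive Pfister forms with $\dim\rho\leq\dim\pi$, and let $x,y\in\mg{F}$.
If $x\rho$ and $y\pi$ have a common subform $\vf$ with $\dim\vf>\frac12\dim\rho$, then $y\pi\simeq x\rho\otimes\lla b_1,\dots,b_m\rra$ for some $m\geq0$ and $b_1,\dots,b_m\in\mg{F}$.
\end{prop}
\begin{proof}
Over the function field of $q_\rho$, the form $q_\vf$ is isotropic, so $q_\pi$ is hyperbolic.
By \cite[Chap.~X, Cor.~4.13]{Lam05}, $q_\pi$ is then the product of $q_\rho$ and a Pfister form.
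Hence $\pi\simeq\rho\otimes\lla b_1,\dots,b_m\rra$.
For $z\in\D(\vf)$ we have $x\rho\simeq z\rho$ and $y\pi\simeq z\pi$.
\end{proof}

We set $\Theta=16\times\la1\ra$.
A $9$-dimensional form $h$ is called \emph{good} if there are a $3$-fold Pfister form $\pi$ and $\lambda,\delta\in\mg{F}$ such that
\[h\simeq\lambda\pi\perp\la\delta\ra\qquad\text{and}\qquad\lambda\pi\perp\delta\pi\simeq\Theta.\]
Then $h$ is positive and $\delta$ represents $\det h$.
The form $9\times\la1\ra$ is good, and a good form stays good over real extensions.
If $\rho$ is a $2$-fold Pfister form and
\begin{equation}\label{E:good}
h\simeq\nu\rho\perp\mu\rho\perp\la\delta\ra\qquad\text{with}\qquad\rho\otimes\la\nu,\mu,\delta,\nu\mu\delta\ra\simeq\Theta,
\end{equation}
then $h$ is good, as one sees by taking $\pi=\rho\otimes\lla\nu\mu\rra$.

\begin{lem}\label{L:good}
Let $h$ be a good form of determinant $\delta$, and let $v$ be a vector with $h(v)=\delta$.
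\begin{enumerate}[$(a)$]
\item Every $5$-dimensional subspace of $v^\perp$ contains a $4$-dimensional subspace of determinant $1$. Hence so does every $6$-dimensional subspace of $h$.
\item If $h\simeq\nu\rho\perp h_5$ with a $2$-fold Pfister form $\rho$, then $h_5\simeq\mu\rho\perp\la\delta\ra$ for some $\mu\in\mg{F}$ satisfying \eqref{E:good}.
\end{enumerate}
\end{lem}
\begin{proof}
By cancellation, $v^\perp\simeq\lambda\pi$.

$(a)$ Write $v^\perp=W\perp\tau$ with $\dim W=5$.
Then $\tau\perp\la\det\tau\ra\simeq x\rho$ for some $2$-fold Pfister form $\rho$.
Proposition~\ref{P:subform} gives $\lambda\pi\simeq x\rho\perp xb\rho$ for some $b$.
Hence $W\simeq\la\det\tau\ra\perp xb\rho$.

$(b)$ A subspace isometric to $\nu\rho$ meets $v^\perp$ in dimension at least $3$.
By Proposition~\ref{P:subform}, $\lambda\pi\simeq\nu\rho\perp\mu\rho$ for some $\mu$.
Then $\pi\simeq\rho\otimes\lla\nu\mu\rra$, which gives \eqref{E:good}, and we cancel $\nu\rho$.
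\end{proof}

\begin{lem}\label{L:multiplier}
Let $h_6\perp h_3$ be a good form, where $\dim h_j=j$.
Then $h_6\perp xh_3$ is good for every $x\in\D\lla\det h_6\rra$.
\end{lem}
\begin{proof}
By Lemma~\ref{L:good}$(a)$ we have $h_6\simeq\nu\rho\perp\beta$ with a $2$-fold Pfister form $\rho$ and a binary form $\beta$ of determinant $\det h_6$.
Hence $x\beta\simeq\beta$.
By Lemma~\ref{L:good}$(b)$ we have $\beta\perp h_3\simeq\mu\rho\perp\la\delta\ra$, and \eqref{E:good} holds.
It follows that
\[h_6\perp xh_3\simeq\nu\rho\perp x\mu\rho\perp\la x\delta\ra.\]
The form $\psi=\mu\rho\perp\delta\rho$ is similar to a Pfister form and contains $\beta$.
As $x$ is a quotient of two values of $\beta$, we get $x\psi\simeq\psi$.
So the second condition in \eqref{E:good} still holds with $x\mu$ and $x\delta$ in place of $\mu$ and $\delta$.
\end{proof}

\begin{lem}\label{L:slots}
Let $\rho$ be a Pfister form.
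Let $\approx$ be an equivalence relation on $\mg{F}\times\mg{F}$ such that
\[(x,y)\approx(xz,y)\ \text{ for } z\in\D(\rho)\cup\D\lla y\rra,\qquad (x,y)\approx(x,yz)\ \text{ for } z\in\D\lla x\rra.\]
If $\rho\otimes\lla x,y\rra\simeq\rho\otimes\lla x',y'\rra$, then $(x,y)\approx(x',y')$.
\end{lem}
\begin{proof}
The given operations preserve $\rho\otimes\lla x,y\rra$, and they allow us to multiply either entry by a square.
Since $(x,y)\approx(xy,y)\approx(xy,x)\approx(y,x)$, we may also interchange the entries.
We claim that
\begin{equation}\label{E:slot}
(x,y)\approx(xz,y)\qquad\text{for all } z\in\D(\rho\otimes\lla y\rra).
\end{equation}
Write $z=s+yt$ with $s,t\in\D(\rho)\cup\{0\}$.
The case $st=0$ is clear.
Otherwise
\[(x,y)\approx(xs,yt/s)\approx(xs(1+yt/s),yt/s)\approx(xz,y).\]

By cancellation, $\rho\otimes\la y,x,xy\ra$ represents $y'$.
So $y'=ys+xz$ with $s\in\D(\rho)\cup\{0\}$ and $z\in\D(\rho\otimes\lla y\rra)\cup\{0\}$.
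If $sz\neq0$, then
\[(x,y)\approx(xz,ys)\approx(xz/ys,ys)\approx(xz/ys,y').\]
If $z=0$, then $(x,y)\approx(x,y')$, and if $s=0$, then $(x,y)\approx(y,y')$.
In each case $(x,y)\approx(x'',y')$ for some $x''$.
Cancellation gives $x'/x''\in\D(\rho\otimes\lla y'\rra)$, and we conclude by \eqref{E:slot}.
\end{proof}

We will parametrize isometries by orthogonal bases $(f_1,\dots,f_n)$ of a given form $h$.
Each value $h(f_j)$ is either \emph{free}, or \emph{prescribed} to be a nonzero constant times a Laurent monomial in $h(f_1),\dots,h(f_{j-1})$.

\begin{prop}\label{P:frames}
Assume that, over every real extension of $F$ and for every choice of $f_1,\dots,f_{j-1}$ satisfying the conditions, the value prescribed for $f_j$, if there is one, is represented by the orthogonal complement of $f_1,\dots,f_{j-1}$.
Then the variety of these bases is rational.
\end{prop}
\begin{proof}
Choose the vectors one at a time.
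At each step the generic fibre is an open subset of an affine space or a smooth affine quadric with a rational point.
\end{proof}

In particular, the variety of isometries between two isometric forms is rational.

\section{Structure constants}

In this section, $G$ is a compact simply connected semisimple group over $\rr$, with maximal torus $T$ and coroot lattice $Q$.
We fix simple roots and let $U$ and $U^-$ be the corresponding maximal unipotent subgroups of $G_\cc$.
On the Weil restriction $\Res(G_\cc)$ we have the anti-automorphism $g\mapsto g^*=\bar g^{-1}$, and $G$ is given by the equation $gg^*=1$.
Complex conjugation acts on $Q$ by $-1$.
Hence $U^*=U^-$, and $\chi(z)^*=\chi(\bar z)$ for $\chi\in Q$.
For a root $\alpha$, we normalize the associated homomorphism $\vf_\alpha:\SL_2\to G_\cc$ so that $\vf_\alpha(m)^*=\vf_\alpha(m^*)$, where $m^*$ is the conjugate transpose of $m$.

The elements of $\Res(T_\cc)$ fixed by $*$ form the split real torus $B=Q\otimes\gm$.
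We set
\[Y=\{g\in\Res(G_\cc)\mid gg^*\in B\}.\]
The map $g\mapsto gg^*$ makes $Y$ a right $G$-torsor over $B$, induced from the $T$-torsor $\Res(T_\cc)\to B$.
For $b,b'\in B(F)$ we write $b\sim b'$ if $b'=gbg^*$ for some $g\in G(F(i))$.
In that case the fibres $Y_b$ and $Y_{b'}$ are isomorphic.
The fibre $Y_b$ has an $F$-point if and only if $b\sim1$.

\begin{prop}\label{P:Y}
The variety $Y$ is stably rational.
\end{prop}
\begin{proof}
Suppose that $gg^*=utu'$ lies in the big cell $UT_\cc U^-$.
Applying $*$ and using the uniqueness of this decomposition, we obtain $u'=u^*$ and $t\in B$.
Hence $u^{-1}g\in Y$.
Thus multiplication is an open immersion $\Res(U)\times Y\to\Res(G_\cc)$.
The target is rational and $\Res(U)$ is an affine space.
\end{proof}

For a root $\alpha$, we call the passage from $b$ to $\alpha^\vee(x)b$ with $x\in\D\lla\alpha(b)\rra$ a \emph{move} at $\alpha$.

\begin{prop}\label{P:moves}
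Let $b\in B(F)$.
\begin{enumerate}[$(a)$]
\item We have $b\sim\chi(x)b$ for $\chi\in Q$ and $x\in\D\la1\ra$.
\item If $b'$ is obtained from $b$ by a move, then $b\sim b'$.
\item If $b\sim1$, then $b$ is obtained from $1$ by finitely many moves at simple roots.
\end{enumerate}
\end{prop}
\begin{proof}
For $(a)$, take $g=\chi(z)$ with $z\bar z=x$.

Let $\alpha$ be a root and $\Delta=\diag(\alpha(b),1)$.
For $m\in\SL_2(F(i))$ we have
\begin{equation}\label{E:rank1}
\vf_\alpha(m)\,b\,\vf_\alpha(m)^*=\vf_\alpha(m\Delta m^*\Delta^{-1})\,b.
\end{equation}
If $x\in\D\lla\alpha(b)\rra$, then the form with matrix $\Delta$ represents $x^{-1}$, so we can choose $m$ with $m\Delta m^*=\diag(x\alpha(b),x^{-1})$.
The right-hand side of \eqref{E:rank1} is then $\alpha^\vee(x)b$.
This proves $(b)$.

For $(c)$, we claim that every $g\in G(F(i))$ satisfies $gg^*=ubu^*$ for some $u\in U(F(i))$ and some $b$ obtained from $1$ by moves at simple roots.
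The uniqueness of the decomposition in the big cell then gives $(c)$.
The group $G(F(i))$ is generated by the groups $\vf_\alpha(\SL_2(F(i)))$ with $\alpha$ simple.
So it suffices to pass from $g$ to $sg$, where $s$ lies in one of them.
Write $su=u_1\vf_\alpha(m)$ with $u_1$ in the unipotent radical of the minimal parabolic subgroup attached to $\alpha$.
Every character takes on $b$ a value which is a sum of squares, since this property is preserved by moves.
So $\Delta$ is anisotropic, and the lower right entry of $m\Delta m^*$ is an element $x^{-1}$ of $\D\lla\alpha(b)\rra$.
Hence $m\Delta m^*=n\,\diag(x\alpha(b),x^{-1})\,n^*$ with $n$ upper unitriangular.
By \eqref{E:rank1},
\[(sg)(sg)^*=u_2\,\alpha^\vee(x)b\,u_2^*\qquad\text{with } u_2=u_1\vf_\alpha(n)\in U(F(i)).\qedhere\]
\end{proof}

\begin{prop}\label{P:criterion}
Let $E\to Z$ be a $G$-torsor over a real variety $Z$, and let $z\in Z(\rr(E))$ be the image of the generic point of $E$.
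Let $X\to Z$ be a dominant morphism such that
\begin{enumerate}[$(i)$]
\item $X$ is stably rational,
\item the torsor is trivial over $\rr(X)$,
\item the fibre $X_z$ is stably rational over $\rr(E)$.
\end{enumerate}
Then $E$ and $G$ are stably birational.
\end{prop}
\begin{proof}
By $(ii)$, the variety $E\times_ZX$ is birational to $X\times G$.
By $(iii)$, it is stably birational to $E$.
\end{proof}

We denote by $S_n(F)$ the group of nonzero sums of $2^n$ squares in $F$.
The next statement is known, as explained in the introduction.
We include a proof, which also illustrates the method.

\begin{prop}\label{P:known}
If $G$ is simple and not of type $\dyn{E}$, then $G$ is stably rational.
\end{prop}
\begin{proof}
The groups $\Sp(m)$ and $\mathbf{U}(m)\cong\SU(m)\rtimes\mathbf{U}(1)$ are rational by the Cayley transform.
Groups of rank $2$ are rational \cite{Vos98}, which covers $\dyn{G}_2$.

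Let $G=\Spin(m)$ and $2^{n-1}<m\leq2^n$.
The special Clifford group $\Gamma$ is a $\gm$-torsor over $\SO(m)$, hence rational, and the spinor norm $\Gamma\to\gm$ is a $G$-torsor.
Its image on $F$-points is $S_n(F)$.
Indeed, let $q$ be the sum of $m$ squares.
Its nonzero values lie in $S_n(F)$.
For $x\in S_n(F)$, the quadratic form $q\perp-xq$ is isotropic, being a subform of dimension greater than $2^n$ of a hyperbolic form of dimension $2^{n+1}$, so $x$ is a product of two values of $q$.
Now apply Proposition~\ref{P:criterion} to the map $X\to\gm$ given by the sum of $2^n$ squares on an open subset $X$ of $\mathbb{A}^{2^n}$.

Let $G$ be of type $\dyn{F}_4$.
Write $b=\prod\alpha_j^\vee(b_j)$, in Bourbaki's numbering.
The moves at the simple roots multiply $b_1,b_2,b_3,b_4$ by elements of $\D\lla b_2\rra$, $\D\lla b_1\rra$, $\D\lla b_2b_4\rra$, $\D\lla b_3\rra$, respectively.
Set $\rho=4\times\la1\ra$.
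By Proposition~\ref{P:moves}, $b\sim1$ implies that
\begin{equation}\label{E:F4}
\lla b_1,b_2\rra\simeq\rho\qquad\text{and}\qquad\lla b_1,b_2,b_3,b_4\rra\simeq\Theta.
\end{equation}
Assume conversely \eqref{E:F4}.
By Lemma~\ref{L:slots}, applied to $\la1\ra$, we may replace $(b_1,b_2)$ by any presentation of $\rho$.
In particular we may take $(1,1)$, or take for $b_2$ any $z\in\D(3\times\la1\ra)$.
So we may multiply $b_3$ by $b_4$ and by $zb_4$, and hence by $z$.
These elements $z$ generate $\D(\rho)$, by the dimension argument used above.
Lemma~\ref{L:slots}, applied to $\rho$ and $(b_3,b_4)$, now gives $b\sim1$.

Let $X\to B$ parametrize pairs of isometries as in \eqref{E:F4}.
Viewing them as orthogonal bases of $\rho$ and $\Theta$, we see from Propositions~\ref{P:subform} and~\ref{P:frames} that $X$ is rational.
Its fibres with a rational point are rational.
We conclude by Propositions~\ref{P:Y} and~\ref{P:criterion}.
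\end{proof}

\section{\texorpdfstring{Stable rationality in types $\dyn{E}_6$, $\dyn{E}_7$ and $\dyn{E}_8$}{Stable rationality in types E6, E7 and E8}}\label{S:E}

Let $G$ now be of type $\dyn{E}_r$ with $r\in\{6,7,8\}$, and set $k=9-r$.
We identify roots with coroots and use the model
\[Q=\Big\{\sum_{j=k+1}^9x_je_j\ \Big|\ x_j\in\zz,\ \sum x_j\in3\zz\Big\},\qquad (x,y)=\sum x_jy_j-\frac19\sum x_j\sum y_j.\]
The simple roots are $e_j-e_{j+1}$ for $k<j\leq8$ and $e_7+e_8+e_9$.
As $Q$ has index $3$ in $\zz^r$, we have $Q/2Q=\ff_2^r$.
Since $\mathbf{GL}_r(\zz)\to\mathbf{GL}_r(\ff_2)$ is surjective, $Q$ has a basis $(\varepsilon_j)_{k<j\leq9}$ with $\varepsilon_j\equiv e_j$ modulo $2$.
We identify the point $\prod\varepsilon_j(c_j)$ of $B$ with the tuple
\[c=(c_1,\dots,c_9),\qquad\text{where } c_1=\dots=c_k=1,\]
and we set $h_c=\la c_1,\dots,c_9\ra$.

Let $\alpha=\sum x_je_j$ be a root.
Up to squares, $\alpha^\vee(x)$ multiplies $c_j$ by $x^{x_j}$, and $\alpha(c)$ equals $\prod c_j^{x_j}\cdot(c_1\cdots c_9)^{\sum x_j}$.
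Proposition~\ref{P:moves} therefore shows that the following operations preserve the class of $c$ under $\sim$.
\begin{enumerate}[(M1)]
\item Replace $(c_{k+1},\dots,c_9)$ by another diagonalization of $\la c_{k+1},\dots,c_9\ra$.
\item For a $3$-element subset $I$ of $\{k+1,\dots,9\}$, multiply the $c_j$ with $j\in I$ by an element of $\D\lla\prod_{j\notin I}c_j\rra$.
\item Multiply $c_4,\dots,c_9$ by an element of $\D\lla c_4\cdots c_9\rra$.
\end{enumerate}
Here (M2) and (M3) come from the roots $\sum_{j\in I}e_j$ and $e_4+\dots+e_9$.
The roots $e_j-e_l$ give the changes of diagonalization that involve two entries.
These generate (M1) by Witt's chain equivalence theorem, whose proof in \cite[Chap.~I, Theorem 5.2]{Lam05} applies equally to hermitian forms.

\begin{prop}\label{P:necessary}
If $c\sim1$, then $h_c$ is good.
\end{prop}
\begin{proof}
The form $h_1$ is good.
A move at $e_j-e_{j+1}$ does not change $h_c$ up to isometry.
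A move at $e_7+e_8+e_9$ preserves goodness by Lemma~\ref{L:multiplier}.
Now apply Proposition~\ref{P:moves}$(c)$.
\end{proof}

For $a_1,\dots,a_4\in\mg{F}$ with $a_j=1$ for $j<k$, we set
\[[a_1,a_2,a_3,a_4]=(1,\,a_1,\,a_2,\,a_1a_2,\,a_3,\,a_1a_3,\,a_2a_3,\,a_1a_2a_3,\,a_4)\in B(F).\]

\begin{prop}\label{P:sufficient}
If $\lla a_1,a_2,a_3,a_4\rra\simeq\Theta$, then $[a_1,a_2,a_3,a_4]\sim1$.
\end{prop}
\begin{proof}
We write $\rho=\lla a_1,a_2\rra$ and $\pi=\lla a_1,a_2,a_3\rra$.
By cancellation and (M1), we may replace $(a_1,a_2,a_3)$ by any presentation of $\pi$ whose first $k-1$ entries are $1$.

Next fix $a_1,a_2$ and consider the relation $\approx$ that $\sim$ induces on the pairs $(a_3,a_4)$.
By (M1), we may multiply $a_3$ by elements of $\D(\rho)$.
Applying (M2) with $I=\{6,7,8\}$ and the factor $a_3a_4$, and then interchanging the entries $5$ and $9$, we get $(a_3,a_4)\approx(a_4,a_3)$.
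For $x\in\D\lla a_1a_2a_4\rra$ we have $x\la a_1a_2,a_4\ra\simeq\la a_1a_2,a_4\ra$, so (M3) and (M1) give $(a_3,a_4)\approx(a_3x,a_4)$.
Since $a_1a_2\in\D(\rho)$, we may multiply $a_4$ by $a_1a_2$ before and after this step.
Hence $(a_3,a_4)\approx(a_3x,a_4)$ for all $x\in\D\lla a_4\rra$.
So Lemma~\ref{L:slots} applies: we may replace $(a_3,a_4)$ by any pair $(a_3',a_4')$ with $\rho\otimes\lla a_3',a_4'\rra\simeq\Theta$.
This settles the case where $a_1=a_2=1$.

It remains to show, for $k\leq j\leq2$, that if $a_l=1$ for all $l<j$, then we can also achieve $a_j=1$.
Let $\sigma=2^{j-1}\times\la1\ra$ and write $\pi\simeq\sigma\perp\pi_1$.
By cancellation, $\pi_1\perp a_4\pi$ represents $1$.
So $1=y+a_4z$ with $y\in\D(\pi_1)\cup\{0\}$ and $z\in\D(\pi)\cup\{0\}$.
If $y\neq0$, then $\sigma\otimes\lla y\rra$ divides $\pi$ by Proposition~\ref{P:subform}, so we may change the presentation of $\pi$ to have $a_3=y$ while keeping $a_l=1$ for $l<j$.
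In either case $a_3\rho\perp a_4\pi$ now represents $1$, so $\rho\perp\la1\ra$ is a subform of $\Theta$.
By Proposition~\ref{P:subform}, $\Theta\simeq\rho\otimes\lla1,b\rra$ for some $b$.
We may thus replace $(a_3,a_4)$ by $(1,b)$, and then interchange $a_j$ and $a_3$.
\end{proof}

The following lemma lets us pass from arbitrary structure constants to those of the above shape without changing the stable birational type.

\begin{lem}\label{L:planes}
Let $h$ be a good form on $V$, and let $V_6$ be a $6$-dimensional subspace of $V$.
The variety $P$ of orthogonal bases $(f_4,\dots,f_9)$ of $V_6$ with $h(f_4)h(f_5)h(f_6)h(f_7)=1$ is stably rational over $F$.
\end{lem}
\begin{proof}
Let $\Pi$ be the $F$-variety of decomposable elements $\omega\in\bigwedge^4V_6$ on which the induced form $\bigwedge^4h$ takes the value $1$.
Such an element determines a $4$-dimensional subspace $U_\omega$ of determinant $1$.
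The variety $\Pi$ is homogeneous under the unitary group of $V_6$, hence smooth and geometrically irreducible.
It has an $F$-point by Lemma~\ref{L:good}$(a)$, so $F(\Pi)$ is real.

The map $P\to\Pi$ given by $\omega=f_4\wedge\dots\wedge f_7$ has a rational generic fibre.
Indeed, we may choose orthogonal vectors $f_4,f_5,f_6$ freely in $U_\omega$, which determines $f_7$, and then an orthogonal basis $f_8,f_9$ of $V_6\cap U_\omega^\perp$.
So it suffices to show that $\Pi$ is stably rational.

Let $\delta\in\mg{F}$ represent $\det h$.
The affine quadric $\Sigma=\{v\in V\mid h(v)=\delta\}$ has an $F$-point and is therefore rational.
Consider
\[\Pi'=\{(\omega,v)\in\Pi\times\Sigma\mid v\perp U_\omega\}.\]
The fibres of $\Pi'\to\Pi$ are the smooth quadrics $h(v)=\delta$ in the $5$-dimensional spaces $U_\omega^\perp$.
The generic one has a rational point by Lemma~\ref{L:good}$(b)$.
Hence $\Pi'$ is a variety stably birational to $\Pi$.

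For the generic point $v$ of $\Sigma$, the space $W=V_6\cap v^\perp$ has dimension $5$, so all elements of $\bigwedge^4W$ are decomposable.
The generic fibre of $\Pi'\to\Sigma$ is thus the quadric in $\bigwedge^4W$ on which $\bigwedge^4h$ equals $1$.
It has a rational point by Lemma~\ref{L:good}$(a)$.
Therefore $\Pi'$ is rational.
\end{proof}

\begin{thm}\label{T:E}
The compact simply connected real groups of types $\dyn{E}_6$, $\dyn{E}_7$ and $\dyn{E}_8$ are stably rational.
\end{thm}
\begin{proof}
Let $B'$ and $B''$ be the subtori of $B$ defined by $c_4c_5c_6c_7=1$ and by $c_4=c_2c_3$, respectively.
Let $Y'$ and $Y''$ be their preimages in $Y$.
These are smooth varieties with a real point.
We show in turn that $Y'$, $Y''$ and $G$ are stably rational.

Let $X_1$ be the variety of triples $(c,c',\phi)$, where $c\in B$ and $c'\in B'$ have the same first three entries and $\phi$ is an isometry $\la c'_4,\dots,c'_9\ra\to\la c_4,\dots,c_9\ra$.
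It surjects onto $B$ and $B'$.
The fibre over $c'$ is the variety of all orthogonal bases of $\la c'_4,\dots,c'_9\ra$, which is rational.
So $X_1$ is rational, and $Y'\times_{B'}X_1$ is stably birational to $Y'$.
By (M1) we have $c\sim c'$ over $\rr(X_1)$, so $Y'\times_{B'}X_1$ is birational to $Y\times_BX_1$.
At the generic point of $Y$ we have $c\sim1$, so $h_c$ is good by Proposition~\ref{P:necessary}.
The generic fibre of $Y\times_BX_1\to Y$ is then stably rational by Lemma~\ref{L:planes}.
With Proposition~\ref{P:Y}, this shows that $Y'$ is stably rational.

Multiplying $c_4,c_8,c_9$ by $c_2c_3c_5c_6c_7$ defines an isomorphism $B'\to B''$.
It is an instance of (M2), with $I=\{4,8,9\}$.
Hence $Y''$ is birational to $Y'$.

For $c\in B''$ we set $\rho=\lla c_2,c_3\rra$ and $\delta=c_5\cdots c_9$, so that $h_c=\rho\perp\la c_5,\dots,c_9\ra$.
Let $X$ be the variety of quadruples $(c,\mu,\phi_1,\phi_2)$, where $c\in B''$, $\mu\in\gm$, and
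\[\phi_1:\la c_5,\dots,c_9\ra\to\la\delta\ra\perp\mu\rho,\qquad\phi_2:\lla c_2,c_3,\delta,\mu\rra\to\Theta\]
are isometries.
It is a torsor under a product of two unitary groups over $B''\times\gm$.
We verify the conditions of Proposition~\ref{P:criterion} for $Y''\to B''$ and $X\to B''$.

$(i)$ We view $\phi_2$ as an orthogonal basis of $\Theta$, ordered so that its first $2^m$ vectors correspond to the Pfister form on the first $m$ slots.
The values $\delta$, $\mu$ and $c_j$ for $k<j\leq3$ are free, and the others are prescribed.
The first $k$ values equal $1$ and cause no difficulty.
Once $2^m+1$ vectors are chosen, Proposition~\ref{P:subform} shows that the Pfister form on the first $m+1$ slots is a subform of $\Theta$.
By cancellation, the prescribed values up to position $2^{m+1}$ are then represented.
Next we view $\phi_1$ as an orthogonal basis of $\la\delta\ra\perp\mu\rho$ with free values $c_5,\dots,c_8$.
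The last value $c_9=\delta/c_5c_6c_7c_8$ is represented, as one sees by comparing determinants.
So $X$ is rational by Proposition~\ref{P:frames}.

$(ii)$ Over $\rr(X)$ we have $c\sim[c_2,c_3,\mu,\delta]$ by (M1), and hence $c\sim1$ by Proposition~\ref{P:sufficient}.

$(iii)$ Over $\rr(Y'')$ we have $c\sim1$, so $h_c$ is good.
Lemma~\ref{L:good}$(b)$, with $\nu=1$, gives an element $\mu_0$ such that
\[\la c_5,\dots,c_9\ra\simeq\la\delta\ra\perp\mu_0\rho\qquad\text{and}\qquad\rho\otimes\lla\delta,\mu_0\rra\simeq\Theta.\]
We view $\phi_1^{-1}$ as an orthogonal basis of $\la c_5,\dots,c_9\ra$ whose first value $\delta$ is prescribed and whose second value $\mu$ is free.
The complement of the first vector is isometric to $\mu_0\rho$.
Hence $\mu\rho\simeq\mu_0\rho$.
So the remaining three values are represented, and the source of $\phi_2$ is isometric to $\Theta$.
By Proposition~\ref{P:frames}, the fibre $X_c$ is rational.

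Thus $G$ is stably birational to $Y''$.
\end{proof}

\section{Arbitrary real groups}

It remains to account for central products and tori.
Let $G$ again be any compact simply connected semisimple real group.
Let $\mathcal{Z}$ be the subspace of $Q/2Q$ on which all roots take even values.
The map $\zeta\mapsto\zeta(-1)$ identifies $\mathcal{Z}$ with the $2$-torsion of the center of $G$.
For $\zeta\in\mathcal{Z}$ and $x\in\mg{F}$, the torsor $Y_{\zeta(x)}$ is induced from the $\mu_2$-torsor of square roots of $x$.
In particular, the products of such elements $\zeta(x)$ that are equivalent to $1$ form a group, because the connecting map of a central isogeny is a homomorphism.

\begin{prop}\label{P:center}
There are a basis $\zeta_1,\dots,\zeta_s$ of $\mathcal{Z}$ and integers $n_1,\dots,n_s\geq1$ such that, for every real field $F$ and all $x_1,\dots,x_s\in\mg{F}$,
\[\zeta_1(x_1)\cdots\zeta_s(x_s)\sim1\quad\iff\quad x_l\in S_{n_l}(F)\ \text{ for } 1\leq l\leq s.\]
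\end{prop}
\begin{proof}
We may assume that $G$ is simple and $\mathcal{Z}\neq0$.
Let $q_m$ denote the quadratic form given by the sum of $m$ squares.
If $2^n$ is the largest power of $2$ dividing $m$, then the group of similarity factors of $q_m$ is $S_n(F)$, by \cite[Prop.~2.3]{AB26} or \cite[Chap.~VIII, Cor.~8.5]{Lam05}.

For $\SU(m)$ with $m$ even, and for $\Sp(m)$, we have $s=1$.
Here $\zeta_1(x)\sim1$ means that $x$ is a similarity factor of the underlying hermitian form.
By Jacobson's Theorem, this means that $x$ is a similarity factor of $q_{2m}$ or $q_{4m}$, respectively.

For $\Spin(m)$, let $\zeta_1$ correspond to the kernel of $\Spin(m)\to\SO(m)$.
Then $\zeta_1(x)\sim1$ if and only if $x$ is a spinor norm, and the spinor norms were determined in the proof of Proposition~\ref{P:known}.
If $4\nmid m$, then $s=1$.
If $4\mid m$, let $\zeta_2$ correspond to the image of $-1$ under $\SU(m/2)\to\Spin(m)$.
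Suppose that $\zeta_1(x_1)\zeta_2(x_2)\sim1$.
Passing to $\SO(m)$, we see that $x_2$ is a similarity factor of $q_m$.
Conversely, any similarity factor $x_2$ of $q_m$ satisfies $\zeta_2(x_2)\sim1$ already in $\SU(m/2)$.
The group property above now gives the statement.

The remaining case is $\dyn{E}_7$, where $s=1$ and $\zeta_1(x)=(1,1,x,\dots,x)$ in the coordinates of Section~\ref{S:E}.
Suppose that $\zeta_1(x)\sim1$.
By Proposition~\ref{P:necessary} and Lemma~\ref{L:good}$(b)$, with $\rho=4\times\la1\ra$ and $\nu=x$, the form $\la1,1,x,x\ra$ is similar to $\rho$, hence isometric to $\rho$.
Thus $\la x,x\ra\simeq\la1,1\ra$, which means that $x\in S_2(F)$.
Conversely, if $x\in S_2(F)$, then $\zeta_1(x)\sim[1,1,1,x]\sim1$ by (M1) and Proposition~\ref{P:sufficient}.
\end{proof}

\begin{thm}\label{T:main}
Every connected linear algebraic group over $\rr$ is stably rational.
\end{thm}
\begin{proof}
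By the Levi decomposition and the Bruhat decomposition, the group is birational to the product of an affine space and a reductive group $M$ with compact derived group.
There is a central extension of $M$ by a quasi-trivial torus whose derived group is simply connected, and it is stably birational to $M$.
So we may assume that the derived group $G$ of $M$ is compact and simply connected.
Then $G$ is a product of absolutely simple groups, and it is stably rational by Proposition~\ref{P:known} and Theorem~\ref{T:E}.

The real torus $C=M/G$ is isomorphic to $\gm^a\times C'$, where $C'$ is a product of copies of $\mathbf{U}(1)$ and $\Res(\gm)$.
Let $T_M$ be the centralizer of $T$ in $M$.
The extension $1\to T\to T_M\to C\to1$ splits over $C'$, because $T$ is a power of $\mathbf{U}(1)$ and the group $H^1(\zz/2\zz,-)$ vanishes on the trivial and the regular integral representation.
Hence $M\cong M_1\times C'$ as a variety, where $M_1$ is the preimage of $\gm^a$.
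As $C'$ is rational, it suffices to treat $M_1$.

Lift the coordinate cocharacters of $\gm^a$ to cocharacters $\chi_1,\dots,\chi_a$ of $(T_M)_\cc$, and set $z_j=\chi_j-\bar\chi_j\in Q$.
Every root $\alpha$ satisfies $\bar\alpha=-\alpha$, so it takes an even value on $z_j$.
For $x\in\gm^a$ let $t=\prod\chi_j(x_j)$ and $b(x)=t\bar t^{-1}=\prod z_j(x_j)$.
The map $g\mapsto g^{-1}t$ identifies $Y_{b(x)}$ with the fibre of $M_1\to\gm^a$ over $x$.
Up to squares, $b(x)=\prod_l\zeta_l(m_l(x))$ for certain monomials $m_l$, where the $\zeta_l$ are as in Proposition~\ref{P:center}.

Let $X$ be the variety of tuples $(x,y_1,\dots,y_s)$ with $x\in\gm^a$ and $y_l\in\mathbb{A}^{2^{n_l}}$ such that
\[m_l(x)=q_{2^{n_l}}(y_l)\qquad\text{for } 1\leq l\leq s.\]
We claim that $X$ is rational.
We may assume that $n_1\leq\dots\leq n_s$.
Call $l$ \emph{new} if $m_l$ is not, up to the square of a monomial, a product of some of $m_1,\dots,m_{l-1}$.
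After applying an automorphism of $\gm^a$ and rescaling the $y_l$, we may assume that the $m_l$ with $l$ new are distinct coordinates.
Their equations then define an open subset of an affine space.
Each remaining equation defines a quadric with a rational point over its function field, because $S_{n_1}\subseteq\dots\subseteq S_{n_s}$ is a chain of groups.
This proves the claim.

By Proposition~\ref{P:center}, the torsor $M_1\to\gm^a$ is trivial over $\rr(X)$.
By the same proposition, the fibre of $X\to\gm^a$ over the real field $\rr(M_1)$ is a product of quadrics with rational points.
Proposition~\ref{P:criterion} now shows that $M_1$ is stably birational to $G$.
\end{proof}

\begin{cor}
Let $H$ be a connected linear algebraic group over $\rr$, and let $F/\rr$ be any field extension.
Then $H(F)/R=\{1\}$, and $H_F$ has weak approximation for every finite set of inequivalent absolute values of $F$.
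If $H_F$ is simply connected, absolutely almost simple and isotropic, then $H(F)$ is generated by the $F$-points of the unipotent radicals of its parabolic subgroups.
\end{cor}
\begin{proof}
The first two statements hold for every stably rational group.
In the last statement, the quotient by the subgroup in question is $H(F)/R$, by \cite[Th\'eor\`eme 7.2]{Gil09}.
\end{proof}

The proof of Theorem~\ref{T:E} multiplies $G$ by the rational variety $X$, and we do not know how to cancel this factor.

\begin{qu}\label{Q:rational}
Are the compact real groups of types $\dyn{E}_6$, $\dyn{E}_7$ and $\dyn{E}_8$ rational?
\end{qu}

\begin{thebibliography}{PTW12}

\bibitem[ACP21]{ACP21}
S.~Alsaody, V.~Chernousov and A.~Pianzola.
On the Tits--Weiss conjecture and the Kneser--Tits conjecture for $\mathrm{E}^{78}_{7,1}$ and $\mathrm{E}^{78}_{8,2}$.
\emph{Forum Math. Sigma} 9 (2021), e75.

\bibitem[AB26]{AB26}
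M.~Archita and K.~J.~Becher.
Totally decomposable algebras with involution and $R$-triviality.
arXiv:2602.10302.

\bibitem[\v{C}es26]{Ces26}
K.~\v{C}esnavi\v{c}ius.
Kneser--Tits over fields of cohomological dimension $\leq2$, with an appendix by A.~Bouthier and F.~Scavia.
arXiv:2611.27803.

\bibitem[Che83]{Che83}
V.~I.~Chernousov.
On the rationality of compact group varieties of classical type.
\emph{Dokl. Akad. Nauk BSSR} 27 (1983).

\bibitem[Che10]{Che10}
V.~Chernousov.
Variations on a theme of groups splitting by a quadratic extension and Grothendieck--Serre conjecture for group schemes $F_4$ with trivial $g_3$ invariant.
\emph{Doc. Math.}, Extra Vol. Suslin (2010).

\bibitem[CP98]{CP98}
V.~I.~Chernousov and V.~P.~Platonov.
The rationality problem for semisimple group varieties.
\emph{J. Reine Angew. Math.} 504 (1998).

\bibitem[EL72]{EL72}
R.~Elman and T.~Y.~Lam.
Pfister forms and $K$-theory of fields.
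\emph{J. Algebra} 23 (1972).

\bibitem[GS10]{GS10}
S.~Garibaldi and N.~Semenov.
Degree 5 invariant of $E_8$.
\emph{Int. Math. Res. Not.} (2010).

\bibitem[Gil09]{Gil09}
Ph.~Gille.
Le probl\`eme de Kneser--Tits.
\emph{Ast\'erisque} 326 (2009), 39--81.

\bibitem[Lam05]{Lam05}
T.~Y.~Lam.
\emph{Introduction to quadratic forms over fields}.
Amer. Math. Soc., 2005.

\bibitem[Mer96]{Mer96}
A.~S.~Merkurjev.
$R$-equivalence and rationality problem for semisimple adjoint classical algebraic groups.
\emph{Publ. Math. IH\'ES} 84 (1996).

\bibitem[PTW12]{PTW12}
R.~Parimala, J.-P.~Tignol and R.~M.~Weiss.
The Kneser--Tits conjecture for groups with Tits-index $E_{8,2}^{66}$ over an arbitrary field.
\emph{Transform. Groups} 17 (2012).

\bibitem[Pla79]{Pla79}
V.~P.~Platonov.
On the problem of the rationality of spinor varieties.
\emph{Dokl. Akad. Nauk SSSR} 248 (1979).

\bibitem[PR94]{PR94}
V.~Platonov and A.~Rapinchuk.
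\emph{Algebraic groups and number theory}.
Academic Press, 1994.

\bibitem[Sch85]{Scha85}
W.~Scharlau.
\emph{Quadratic and Hermitian forms}.
Springer, 1985.

\bibitem[Sem16]{Sem16}
N.~Semenov.
Motivic construction of cohomological invariants.
\emph{Comment. Math. Helv.} 91 (2016).

\bibitem[Tha99]{Tha99}
N.~Q.~Thang.
Rationality of almost simple algebraic groups.
\emph{J. Math. Kyoto Univ.} 39 (1999).

\bibitem[Vos98]{Vos98}
V.~E.~Voskresenski\u{\i}.
\emph{Algebraic groups and their birational invariants}.
Amer. Math. Soc., 1998.

\bibitem[Wei71]{Wei71}
B.~Weisfeiler.
Semisimple algebraic groups which are split over a quadratic extension.
\emph{Izv. Akad. Nauk SSSR Ser. Mat.} 35 (1971).

\end{thebibliography}

\end{document}
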